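\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\B{\mathbb{B}}
\def\S{\mathbb{S}}
\def\T{\mathbb{T}}
\def\V{\mathbb{V}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\interior}{int}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Sobolev parametrization of metric spheres in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\ge 3$, we show that every Ahlfors $n$-regular and linearly locally contractible $n$-sphere is the image of $\S^n$ under a continuous $W^{1,p}$ map of degree one if and only if $p<2$. For $n\ge4$ the maps may be taken to be uniform limits of homeomorphisms. Spheres that are smooth outside a set of embedding codimension $k$ have homeomorphic $W^{1,p}$ parametrizations for all $p<k$, and this range is sharp for each $2\le k\le n$.
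\end{abstract}

\maketitle

\section{Introduction}

A \emph{Sobolev parametrization} of a metric $n$-sphere $X$ is a continuous map $\S^n\to X$ of class $W^{1,p}$ that is topologically non-degenerate. One may ask for a homeomorphism, for a uniform limit of homeomorphisms, or only for a map of degree one. A quasisymmetric homeomorphism onto an Ahlfors $n$-regular sphere belongs to $W^{1,n}$ \cite{HKST}, so the existence of such maps is a weak form of the quasisymmetric parametrization problem. Heinonen and Semmes consider Sobolev substitutes of this kind in connection with double suspensions \cite[Questions 12--14]{HS}; see \cite{DPT} for a survey of their list.

For $n=2$ the weak form has a positive answer in great generality. Bonk and Kleiner \cite{BK} proved that Ahlfors $2$-regular, linearly locally contractible (LLC) $2$-spheres are quasisymmetric to $\S^2$, and Lytchak and Wenger \cite{LW} obtained the parametrization by minimizing Sobolev energy. By theorems of Meier and Wenger \cite{MW} and of Ntalampekos and Romney \cite{NR1,NR2}, \emph{every metric $2$-sphere of finite area has a $W^{1,2}$ parametrization that is a uniform limit of homeomorphisms.}

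For $n\ge3$ the quasisymmetric statement is false, by examples of Semmes \cite{Sem1}, Heinonen and Wu \cite{HW}, Pankka and Wu \cite{PW}, and Pankka and Vellis \cite{PV}. Their arguments rest on the quasi-invariance of modulus, which Sobolev maps lack. The general positive results concern maps from $X$ to $\S^n$ \cite{Sem2}, or currents \cite{BMW}. This leaves the following problem: \emph{for which $p$ does every Ahlfors $n$-regular and LLC $n$-sphere have a $W^{1,p}$ parametrization?} We know of no earlier answer for any $p\le n$. The critical exponent turns out to be $2$ in every dimension.

\begin{thm}\label{thm:general}
Let $n\ge3$.
\begin{itemize}
\item[(a)] For every quasiconvex metric $n$-sphere $X$ there is a continuous map $f\colon\S^n\to X$ of degree one that belongs to $W^{1,p}$ for all $p<2$. If $n\ge4$, then $f$ may be taken to be a uniform limit of homeomorphisms.
\item[(b)] There is an Ahlfors $n$-regular and LLC geodesic $n$-sphere $X$ for which every continuous map in $W^{1,2}(\S^n,X)$ has degree zero.
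\end{itemize}
\end{thm}

Ahlfors $n$-regular and LLC $n$-spheres are quasiconvex \cite[Theorem B.6]{Sem2}, so the two parts are complementary. Part (b) shows that the two-dimensional Sobolev uniformization theorem has no analog in higher dimensions, even if the exponent $n$ is lowered to $2$ and injectivity is given up entirely.

Following \cite{PV}, a metric sphere $(\S^n,d)$ is \emph{almost smooth}, with \emph{singular set} $E$, if $d$ is the completion of the length metric of a smooth Riemannian metric on the complement of the compact set $E$. For these spheres we obtain homeomorphisms, and the critical exponent is the embedding codimension of $E$; see Section \ref{sec:pre} for the definition.

\begin{thm}\label{thm:smooth}
Let $n\ge3$ and $2\le k\le n$.
\begin{itemize}
\item[(a)] If the singular set of an almost smooth $n$-sphere $X$ has embedding codimension at least $k$, then there is a homeomorphism $\S^n\to X$ that belongs to $W^{1,p}$ for all $p<k$.
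\item[(b)] There is an Ahlfors $n$-regular and LLC sphere $X$ as in {\rm(a)} for which no uniform limit of homeomorphisms $\S^n\to X$ belongs to $W^{1,k}$. Its singular set is a Cantor set if $k=2$, a round $(n-k)$-sphere if $2<k<n$, and a point if $k=n$. For $k=2$ and $k=n$, every continuous map in $W^{1,k}(\S^n,X)$ has degree zero.
\end{itemize}
\end{thm}

For $k=n$, part (b) strengthens the main theorem of \cite{PV}, where quasiconformal homeomorphisms are excluded. We do not decide whether, for $p<2$, \emph{homeomorphic} parametrizations exist for all Ahlfors regular and LLC spheres, or whether the last assertion of Theorem \ref{thm:general}(a) holds for $n=3$.

The examples are built from the Bing--Blankinship construction of Pankka and Vellis \cite{PV}, which combines ideas of Bing \cite{Bing} and Blankinship \cite{Bla}. The device of planting finite truncations near a point also comes from \cite{PV,Sem1}. The decisive property is that a spanning disc meets the $m$th generation of tubes at least $2^m$ times, a count that goes back to Freedman and Skora \cite{FSk}. In \cite{PV} it bounds from below the area of $(n-2)$-tori in the Euclidean sphere. We use it to bound the area of the discs in the metric sphere; Freedman and Starbird \cite{FSt} make a related count for planes. To handle non-injective maps, we derive the count from a norm on a free group and replace modulus by a Riesz potential.

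The existence proofs combine two known devices. One is the projection onto a skeleton, used for Sobolev maps by Haj{\l}asz \cite{Haj}. The other is the thinning of codimension two tubes, used by Onninen and Pankka \cite{OP} to construct wild Sobolev involutions.

After the preliminaries, we construct the examples in Section \ref{sec:spheres} and count intersections in Section \ref{sec:count}. Section \ref{sec:energy} turns the count into energy estimates, from which the non-existence statements follow in Section \ref{sec:negative}. Section \ref{sec:squeeze} contains a squeezing construction, and Section \ref{sec:positive} applies it to prove the existence statements.

\section{Preliminaries}\label{sec:pre}

We fix terminology on Sobolev maps and on codimension, and then recall the tubes on which the examples are based.

\subsection{Metric spheres and Sobolev maps}

We write a metric $n$-sphere as $X=(\S^n,d)$, where $d$ induces the usual topology, and we identify $\S^n$ with $\R^n\cup\{\infty\}$ by stereographic projection. The space $X$ is \emph{Ahlfors $n$-regular} if balls of radius $r\le\diam X$ have Hausdorff $n$-measure comparable to $r^n$. It is \emph{LLC} if, for some $C$, each sufficiently small ball $B(x,r)$ contracts in $B(x,Cr)$. It is \emph{quasiconvex} if, for some $C$, any two points $x,y$ are joined by a path of length at most $Cd(x,y)$.

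A continuous map $f\colon\S^n\to X$ belongs to $W^{1,p}$ if there is $g\in L^p(\S^n)$ such that $u\circ f\in W^{1,p}(\S^n)$ and $|\nabla(u\circ f)|\le g$ a.e.\ for every $1$-Lipschitz function $u$ on $X$ \cite{Res}. The least such $g$ is denoted by $|Df|$. If $X$ is a Riemannian manifold, a continuous $W^{1,p}$ map can be approximated by smooth maps, uniformly and in $W^{1,p}$, by mollifying and projecting.

The Riesz potential of a function $G\ge0$ on $\R^n$ is
\[
IG(x)=\int_{\R^n}\frac{G(y)}{|x-y|^{n-1}}\,dy=\int_{\S^{n-1}}\int_0^\infty G(x+re)\,dr\,de .
\]
For $n\ge3$ the Hardy--Littlewood--Sobolev inequality \cite[Chapter V]{Stein} gives
\begin{equation}\label{eq:HLS}
\|IG\|_{n}\le C\|G\|_{n/2}.
\end{equation}

\subsection{Embedding codimension}

A \emph{triangulation} of $\S^n$ is a bilipschitz identification of $\S^n$ with a finite simplicial complex. A compact set $E\subset\S^n$ has \emph{embedding codimension at least $k$} if there are triangulations of arbitrarily small mesh whose $(k-1)$-skeleta miss $E$. This is the general position property behind \v{S}tan'ko's dimension of embedding; see \cite{Edw}. By general position, a smooth closed submanifold of codimension $k$ has this property.

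\subsection{The Bing--Blankinship necklace}

Let $\V=\B^2\times\S^1$ be an unknotted solid torus in $\S^3$, parametrized so that the circles $\{y\}\times\S^1$ are preferred longitudes. Let $\varphi_1,\varphi_2\colon\V\to\interior\V$ parametrize in the same way the components $\V_1,\V_2$ of the untwisted Bing double. We use the following classical facts. Each $\V_a$ contracts in $\V$. The link $\V_1\cup\V_2$ is trivial in $\S^3$, so the fundamental group of its exterior is freely generated by meridians $x_1,x_2$. In this group the longitudes of $\V$, $\V_1$ and $\V_2$ are trivial, and the meridian of $\V$ is conjugate to $[x_1,x_2]^{\pm1}$.

Let $\T=\B^2\times(\S^1)^{n-2}=\V\times(\S^1)^{n-3}$. Define $\Phi_a\colon\T\to\T$, for $a=1,2$, as the cyclic permutation of the $n-2$ circle factors followed by $\varphi_a\times\id$. Put
\[
\T_a=\Phi_a(\T),\qquad \Omega=\T\setminus\interior(\T_1\cup\T_2),
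\]
and let $\Phi_w=\Phi_{a_1}\circ\cdots\circ\Phi_{a_m}$ for a word $w=a_1\cdots a_m$. Loops in the tori $\{y\}\times(\S^1)^{n-2}$, $y\in\partial\B^2$, are called \emph{longitudes}.

We embed $\T$ smoothly in a round ball $B$ whose closure lies in the shell $\{1/2<|x|<1\}\subset\R^n$, in such a way that longitudes have linking number zero with the core $\{0\}\times(\S^1)^{n-2}$. For instance, place the core in a hyperplane and let the normal of the hyperplane be one of the framing vectors. For a loop $\sigma$ outside $\interior\T$, we write $\lk\sigma$ for its linking number with the core.

We need the following shrinking lemma, due to Bing for $n=3$.

\begin{lem}[{\cite[Lemma 3.4]{PV}}]\label{lem:shrink}
Given $\ell\ge0$ and $\varepsilon>0$, there are $m\ge\ell$ and a diffeomorphism of $\T$, compactly supported in the interior of $\bigcup_{|w|=\ell}\Phi_w(\T)$, that takes each $\Phi_w(\T)$ with $|w|=m$ to a set of diameter less than $\varepsilon$.
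\end{lem}

By iteration we obtain integers $0=m_0<m_1<\cdots$ and diffeomorphisms $H_0=\id,H_1,\dots$ of $\T$ with two properties. First, $H_{i+1}=H_i$ outside a compact subset of the interior of the tubes of level $m_i$. Second, for $i\ge1$ the map $H_i$ takes these tubes to sets of diameter less than $1/i$. Set $\psi_w=H_{i+1}\circ\Phi_w$ for $m_i\le|w|<m_{i+1}$, and $T_w=\psi_w(\T)$. Then:
\begin{itemize}
\item[(N1)] $T_\emptyset=\T$, and $\psi_\emptyset$ is the identity near $\partial\T$;
\item[(N2)] $T_{wa}=\psi_w(\T_a)$, and $\psi_{wa}=\psi_w\circ\Phi_a$ near $\partial\T$;
\item[(N3)] $\max_{|w|=m}\diam T_w\to0$ as $m\to\infty$.
\end{itemize}
Thus $E=\bigcap_m\bigcup_{|w|=m}T_w$ is a Cantor set. It has embedding codimension at least $2$. Indeed, the $1$-skeleton of a fine generic triangulation misses the cores of the tubes of level $m$, and a radial diffeomorphism supported in these tubes moves it off the tubes of level $m+1$.

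On $\pi_1(\T)=\Z^{n-2}$ the maps $\Phi_1$ and $\Phi_2$ induce the same nilpotent shift. Since $\T$ is aspherical, (N2) shows that
\begin{equation}\label{eq:contract}
T_{wv}\text{ contracts in }T_w\text{ whenever }|v|=n-2.
\end{equation}

\section{Necklace spheres}\label{sec:spheres}

In this section we equip the necklace with metrics of the type introduced by Semmes \cite{Sem1}. Throughout, $\lambda=3/4$, so that
\begin{equation}\label{eq:lambda}
2\lambda^n<1<2\lambda^2\qquad\text{for all }n\ge3 .
\end{equation}

\subsection{The metrics}

Fix a smooth Riemannian metric $g$ on $\S^n$ that is Euclidean on $\{|x|\le2\}\setminus\T$ and near $\partial\T$, and that satisfies $\Phi_a^*g=\lambda^2g$ near $\partial\T$ for $a=1,2$. We define the following length spaces.

The sphere $X_m$ carries the metric $g$ outside $\T$, and the metric $\lambda^{2|w|}(\psi_w)_*g$ on $\psi_w(\Omega)$ for $|w|<m$ and on $T_w$ for $|w|=m$. By (N1) and (N2) this metric is smooth.

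The sphere $X_\infty$ is the completion of $\S^n\setminus E$, with the metric $g$ outside $\T$ and the metric $\lambda^{2|w|}(\psi_w)_*g$ on every $\psi_w(\Omega)$.

The sphere $X_*$ is the completion of $\S^n\setminus\{0\}$ with the following metric. Outside the unit ball it is $g$. For each $j\ge0$, the map $x\mapsto2^jx$ is a similarity of ratio $2^j$ from the shell $\{2^{-j-1}\le|x|\le2^{-j}\}$ onto the shell $\{1/2\le|x|\le1\}$ of $X_{j^2}$.

We write $X_m^k$ and $X_*^k$ for the corresponding spaces in dimension $k\ge3$.

\begin{lem}\label{lem:regular}
The spaces $X_\infty$ and $X_*$ are almost smooth, Ahlfors $n$-regular and LLC $n$-spheres, with singular sets $E$ and $\{0\}$, respectively.
\end{lem}

\begin{proof}
The argument is that of \cite{Sem1} and \cite[Section 7]{PW}. We call certain sets \emph{cells} and give them \emph{scales}. The whole sphere is a cell of scale $1$. In $X_\infty$ the other cells are the tubes $T_w$, of scale $\lambda^{|w|}$. In $X_*$ they are the balls $\{|x|\le2^{-j}\}$, of scale $2^{-j}$, and the tubes $2^{-j}T_w$ with $|w|\le j^2$, of scale $2^{-j}\lambda^{|w|}$.

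The cells form a tree under inclusion, and the scale of a cell is between one half of the scale of its parent and that scale. The \emph{piece} of a cell is what remains when the interiors of its children are removed. Up to scaling, a piece together with the adjacent pieces is isometric to one of finitely many compact Riemannian manifolds. Summing geometric series and using $2\lambda^n<1$, we find $C\ge1$ such that every cell $Q$ of scale $s$ has these properties:
\begin{enumerate}
\item $\diam Q\le Cs$, and the volume of $Q$ lies between $s^n/C$ and $Cs^n$;
\item if $Q$ has a parent, then the $(s/C)$-neighborhood of $Q$ lies in it;
\item balls of radius at most $s/C$ centered in the piece of $Q$ are $C$-bilipschitz to Euclidean balls of the same radius.
\end{enumerate}
By (1) and (2), completion adds one point for each infinite chain of cells. By (N3) the result is $\S^n$ with its usual topology. The added points form a set of $n$-measure zero.

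Let $B(x,r)$ be a small ball. If $x$ lies in a piece of scale at least $Cr$, then (3) gives both the volume bounds and contractibility. Otherwise $x$ lies in a cell of scale between $Cr$ and $2Cr$, and $B(x,r)$ is contained in the parent of that cell. This gives the upper volume bound. By \eqref{eq:contract}, the parent contracts in an ancestor at most $n$ generations above it, which gives linear local contractibility. Finally, $B(x,r)$ contains either a cell of scale comparable to $r$ or a ball as in (3) of radius comparable to $r$. This gives the lower volume bound.
\end{proof}

For $2<k<n$, identify a closed tubular neighborhood of a round sphere $\S^{n-k}\subset\S^n$ with $\{x\in\R^k:|x|\le2\}\times\S^{n-k}$. Give it the product metric from $X_*^k\times\S^{n-k}$ and extend this metric smoothly to the rest of $\S^n$. The resulting sphere $Y_k$ is almost smooth with singular set $\{0\}\times\S^{n-k}$. It is Ahlfors $n$-regular and LLC, because both properties concern small balls and pass to products with closed Riemannian manifolds.

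\subsection{Transversal coordinates}

Fix a closed disc $\Delta\subset\B^2$ with $\Delta\times(\S^1)^{n-2}\subset\interior\Omega$. Fix also a smooth map $P\colon\T\to\R^2$, supported in $\interior\Omega$, with $P(y,\zeta)=y$ for $y\in\Delta$. Let $P_w\colon\S^n\to\R^2$ be $P\circ\psi_w^{-1}$ on $T_w$ and zero elsewhere.

The maps $P_w$ have disjoint supports. Moreover $P_w$ is $C\lambda^{-|w|}$-Lipschitz on $X_\infty$, and on $X_m$ if $m>|w|$. Hence a continuous Sobolev map $f$ into $X_\infty$ or $X_{m+1}$ satisfies
\begin{equation}\label{eq:G}
G_m(f):=\sum_{|w|=m}|\nabla(P_w\circ f)|^2\le C\lambda^{-2m}|Df|^2\quad\text{a.e.},
\end{equation}
with $C$ independent of $m$.

For $y\in\interior\Delta$ let
\[
L_m(y)=\bigcup_{|w|=m}\psi_w\bigl(\{y\}\times(\S^1)^{n-2}\bigr).
\]
This is a link of $2^m$ tori, and $P_w=y$ on its $w$th component.

\section{Intersections of discs with the necklace}\label{sec:count}

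The aim of this section is the following version of the Freedman--Skora count; compare \cite[Corollary 4.2]{PV}. The disc may leave the tube $\T$ arbitrarily, which is needed for non-injective parametrizations.

\begin{prop}\label{prop:count}
Let $\sigma$ be a loop in $\S^n\setminus\T$ with $\lk\sigma\ne0$, and let $y\in\interior\Delta$. Every singular disc in $\S^n$ that is bounded by $\sigma$ and transverse to $L_m(y)$ meets $L_m(y)$ in at least $2^m$ points of its domain.
\end{prop}

Let $\mathbb F$ be the free group on the letters $x_w$, $|w|=m$. Define $u_w=x_w$ for $|w|=m$, and $u_w=[u_{w1},u_{w2}]$ for $|w|<m$. For $u\in\mathbb F$, let $\|u\|$ be the least number of conjugates of the elements $x_w^{\pm1}$ whose product is $u$.

\begin{lem}\label{lem:norm}
For $|w|\le m$ and $q\ne0$ we have $\|u_w^q\|\ge2^{m-|w|}$.
\end{lem}

\begin{proof}
This is clear for $|w|=m$. Let $|w|<m$, and write $a=u_{w1}$ and $b=u_{w2}$. These elements lie in free factors $\mathbb F_1$ and $\mathbb F_2$ generated by complementary sets of letters. By induction it suffices to show that $\|[a,b]^q\|\ge2\min(\|a\|,\|b\|)$.

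Let $Y$ consist of bouquets of circles for $\mathbb F_1$ and $\mathbb F_2$, joined by an edge with midpoint $o$. If $[a,b]^q$ is a product of $N$ conjugates of generators and their inverses, then there is a map to $Y$ from a disc with $N$ holes with the following boundary values. Each inner boundary circle goes once around a circle of a bouquet. The outer boundary spells $[a,b]^q$ and passes through $o$ exactly $4|q|$ times, once between each two consecutive syllables.

Make the map transverse to $o$. The preimage of $o$ consists of circles and of $2|q|\ge2$ disjoint arcs ending on the outer boundary. At least two of these arcs are outermost, and they cut off disjoint discs with holes. The outer boundary of each of these spells a single syllable $a^{\pm1}$ or $b^{\pm1}$. Each therefore has at least $\min(\|a\|,\|b\|)$ holes.
\end{proof}

\begin{lem}\label{lem:rose}
There is a homomorphism $\pi_1(\S^n\setminus L_m(y))\to\mathbb F$ that takes the meridians of $L_m(y)$ to conjugates of the elements $x_w^{\pm1}$, and takes each loop $\sigma$ in $\S^n\setminus\T$ to a conjugate of $u_\emptyset^{\pm\lk\sigma}$.
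\end{lem}

\begin{proof}
Let $R$ be a bouquet of circles with fundamental group $\mathbb F$. By downward induction on $|w|$ we construct maps $\Theta_w\colon T_w\setminus L_m(y)\to R$. We require that, in the coordinates $\psi_w$, the map $\Theta_w$ kill the longitudes of $\partial\T$ and take the meridian to a conjugate of $u_w^{\pm1}$.

For $|w|=m$, compose the map $(z,\zeta)\mapsto(z-y)/|z-y|$ with the loop $x_w$.

For $|w|<m$, consider the composition
\[
\Omega\longrightarrow\S^3\setminus\interior(\V_1\cup\V_2)\longrightarrow\S^1\vee\S^1\longrightarrow R .
\]
The first map forgets the factor $(\S^1)^{n-3}$. The second induces the isomorphism given by the meridians $x_1,x_2$. The third sends $x_a$ to $u_{wa}^{\pm1}$, with the sign that occurs for $\Theta_{wa}$.

On $\partial\T_a$ this composition kills the longitudes. By (N2), it and $\Theta_{wa}$ then induce conjugate homomorphisms on the fundamental group of this boundary component. Since $R$ is aspherical, the two restrictions are homotopic, and we can glue the maps after a homotopy in a collar. On $\partial\T$ the composition kills the longitudes and takes the meridian to a conjugate of $[u_{w1}^{\pm1},u_{w2}^{\pm1}]^{\pm1}$. This element is conjugate to $u_w^{\pm1}$, which completes the induction.

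Finally, take a map $\S^n\setminus\interior\T\to\S^1$ that induces $\lk$, and compose it with the loop $u_\emptyset^{\pm1}$. Since $\lk$ vanishes on longitudes, this map can be glued to $\Theta_\emptyset$ in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
If the disc has $N$ intersection points, then $\sigma$ is a product of $N$ conjugates of meridians of $L_m(y)$ and their inverses. Lemmas \ref{lem:rose} and \ref{lem:norm} give $N\ge\|u_\emptyset^{\pm\lk\sigma}\|\ge2^m$.
\end{proof}

\section{Energy estimates}\label{sec:energy}

We first average the count over cylinders and obtain an estimate along a single loop. We then average over loops. In this section gradients and integrals in the domain are Euclidean, and constants do not depend on $m$.

\begin{prop}\label{prop:potential}
Let $F\colon\S^n\to\S^n$ be smooth, with $F(\infty)\notin\T$. Let $\sigma$ be a smooth closed curve in $\R^n\setminus F^{-1}(\T)$ with $\lk(F\circ\sigma)\ne0$. Then
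\[
\int_\sigma IG_m(F)\,ds\ge c\,2^m ,
\]
where $c>0$ depends only on $n$ and $\Delta$.
\end{prop}

\begin{proof}
Parametrize $\sigma$ by arc length. Fix $e\in\S^{n-1}$ and put $U(s,r)=F(\sigma(s)+re)$ for $r\ge0$. The set $F^{-1}(\T)$ is compact in $\R^n$, so for large $r_0$ the convex hull of $\sigma+r_0e$ misses it. Thus the part $r\le r_0$ of $U$ extends to a singular disc bounded by $F\circ\sigma$, and the added cap misses $\T$.

By Sard's theorem, almost every $y\in\Delta$ is a regular value of all the maps $P_w\circ U$ with $|w|=m$. For such $y$ the disc is transverse to $L_m(y)$, and Proposition \ref{prop:count} gives
\[
\sum_{|w|=m}\#(P_w\circ U)^{-1}(y)\ge2^m .
\]
Both partial derivatives of $(s,r)\mapsto\sigma(s)+re$ have length one. So the Jacobian of $P_w\circ U$ is bounded in absolute value by $|\nabla(P_w\circ F)|^2$ evaluated at $\sigma(s)+re$. The area formula yields
\[
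2^m|\Delta|\le\int_\sigma\int_0^\infty G_m(F)(\sigma(s)+re)\,dr\,ds .
\]
Integration over $e$ proves the claim.
\end{proof}

\begin{prop}\label{prop:conformal}
Every continuous map $F\in W^{1,n}(\S^n,X_{m+1})$ of nonzero degree satisfies
\[
\int_{\S^n}|DF|^n\ge c\,(2\lambda^2)^{\frac{mn}{n+1}} .
\]
\end{prop}

\begin{proof}
By approximation we may assume that $F$ is smooth. Fix a closed tubular neighborhood $N=\S^1\times\B^{n-1}$ of a circle with linking number one, disjoint from $\T$. Fix also a smooth map $\beta\colon\S^n\to\R^{n-1}$, supported outside $\T$, that extends the projection $N\to\B^{n-1}$. Its Lipschitz constant on $X_{m+1}$ is bounded independently of $m$.

Since $F$ is surjective, we may rotate the domain so that $F(\infty)\notin\T\cup N$. The $n$-energy is conformally invariant, so we may compute it in $\R^n$.

For almost every $z\in\B^{n-1}$, the set $F^{-1}(\S^1\times\{z\})$ is a closed $1$-manifold in $\R^n$. Its components map to $\S^1\times\{z\}$ with degrees whose sum is $\deg F$. One of them therefore satisfies the hypothesis of Proposition \ref{prop:potential}, and
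\[
c\,2^m\le\int_{(\beta\circ F)^{-1}(z)}IG_m(F)\,ds .
\]
Integrate over $z$. The coarea formula, H\"older's inequality, \eqref{eq:HLS} and \eqref{eq:G} give
\begin{align*}
2^m&\le C\int_{\R^n}IG_m(F)\,|DF|^{n-1}\le C\|IG_m(F)\|_n\|DF\|_n^{n-1}\\
&\le C\|G_m(F)\|_{n/2}\|DF\|_n^{n-1}\le C\lambda^{-2m}\|DF\|_n^{n+1}.\qedhere
\end{align*}
\end{proof}

\section{Non-existence of parametrizations}\label{sec:negative}

We treat first the sphere $X_\infty$. This proves Theorem \ref{thm:general}(b) and the case $k=2$ of Theorem \ref{thm:smooth}(b).

\begin{proof}[Proof of Theorem \ref{thm:general}(b)]
Suppose that $f\in W^{1,2}(\S^n,X_\infty)$ is continuous and has nonzero degree. In this proof, distances in the target are those of the round sphere.

Fix a smooth circle $\gamma$ outside $\T$ with $\lk\gamma=1$. After a rotation of the domain, $f(\infty)\notin\T\cup\gamma$. Choose $\varepsilon>0$ so that the three sets $\T$, $\gamma$ and $\{f(\infty)\}$ are at mutual distances greater than $4\varepsilon$.

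Let $F_0$ be a smooth map within $\varepsilon$ of $f$ and transverse to $\gamma$. Some component $\sigma\subset\R^n$ of $F_0^{-1}(\gamma)$ maps to $\gamma$ with nonzero degree. Choose $\rho>0$ so that $F_0\circ(\sigma+z)$ is within $\varepsilon$ of $F_0\circ\sigma$ whenever $|z|\le\rho$.

Let $F$ be any smooth map within $\varepsilon$ of $f$. Then Proposition \ref{prop:potential} applies to $F$ and each curve $\sigma+z$ with $|z|\le\rho$. Moreover, $G_m(F)$ is supported in the compact set $Q=\{x:\dist(f(x),\T)\le\varepsilon\}\subset\R^n$. Since $\int_{|z|\le\rho}|x+z|^{1-n}dz\le C\rho$ for all $x$, integration over $z$ gives
\begin{equation}\label{eq:L1}
2^m\le C\int_QG_m(F),
\end{equation}
where $C$ depends on $\sigma$ and $\rho$ but not on $m$ or $F$.

To apply this to $f$, fix $m$. Take a Lipschitz function $\chi\colon X_\infty\to[0,1]$ that equals $1$ near $E$ and is supported in the interior of the tubes of level $m+1$. Take also a Lipschitz map $q'\colon X_\infty\to\R^{n+1}$ uniformly close to the inclusion $\iota$ of the round sphere. Let $q$ be the radial projection to $\S^n$ of $\chi q'+(1-\chi)\iota$. Then $q\colon X_\infty\to\S^n$ is Lipschitz. If $q'$ is close enough to $\iota$, then $q$ is within $\varepsilon/2$ of the identity and $P_w\circ q=P_w$ for $|w|=m$.

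Now let smooth maps $F$ converge to $q\circ f$ uniformly and in $W^{1,2}$. Then $G_m(F)\to G_m(f)$ in $L^1(Q)$. By \eqref{eq:L1} and \eqref{eq:G},
\[
(2\lambda^2)^m\le C\int_Q|Df|^2\qquad\text{for all }m .
\]
This contradicts \eqref{eq:lambda}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}(b)]
It remains to treat $3\le k\le n$. Fix a smooth map $\Lambda\colon\S^k\to\S^k$ of degree one with the following properties: it is the identity near the closure of the ball $B$ that contains the $k$-dimensional tube $\T$, it satisfies $\Lambda^{-1}(\T)=\T$, and it equals $\infty$ outside a compact subset of $\{1/2<|x|<1\}$. The formula $\pi_j(x)=\Lambda(2^jx)$ defines a $C2^j$-Lipschitz map $X_*^k\to X_{j^2}^k$ of degree one.

Let $k=n$, and suppose that $f\in W^{1,n}(\S^n,X_*)$ is continuous and has nonzero degree. Proposition \ref{prop:conformal}, applied to $\pi_j\circ f$, gives
\begin{equation}\label{eq:blowup}
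(2\lambda^2)^{\frac{(j^2-1)k}{k+1}}\le C\,2^{jk}\int_{\S^n}|Df|^k\qquad\text{for all }j\ge1 .
\end{equation}
This is impossible.

Let $k<n$. Regard $\pi_j$, for $j\ge1$, as a $C2^j$-Lipschitz map $Y_k\to X_{j^2}^k$ that ignores the factor $\S^{n-k}$ and equals $\infty$ outside the set $W=\{|x|\le1/2\}\times\S^{n-k}$. Suppose that $f\in W^{1,k}(\S^n,Y_k)$ is a uniform limit of homeomorphisms.

Let $\delta\colon\B^k\to Y_k$ be a transversal disc $x\mapsto(x,\xi_0)$. Take a homeomorphism $h$ close to $f$ and a smooth map $\tau\colon\B^k\to\S^n$ close to $h^{-1}\circ\delta$. Then $f\circ O\circ\tau$ is close to $\delta$ for all $O$ in a compact neighborhood $\mathcal U$ of the identity in $SO(n+1)$. We may therefore assume that $f\circ O\circ\tau$ is homotopic to $\delta$ through maps that keep $\partial\B^k$ outside $W$.

Let $F$ be a smooth approximation of $\pi_j\circ f$, obtained by mollifying at a small scale. For each $O\in\mathcal U$, the map $F\circ O\circ\tau$ equals $\infty$ near $\partial\B^k$. It thus extends by a constant to a smooth map $\S^k\to X_{j^2}^k$ of degree $\pm1$. Apply Proposition \ref{prop:conformal} in dimension $k$ and integrate over $\mathcal U$. By invariance of Haar measure,
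\[
(2\lambda^2)^{\frac{(j^2-1)k}{k+1}}\le C\int_{\mathcal U}\int_{\B^k}|DF|^k(O\tau(x))\,dx\,dO\le C\int_{\S^n}|DF|^k ,
\]
where $C$ does not depend on $j$ or $F$. Letting $F\to\pi_j\circ f$, we reach \eqref{eq:blowup} again.
\end{proof}

\section{Squeezing onto polyhedra}\label{sec:squeeze}

In this section we show that a continuous map which is Lipschitz on a suitable increasing sequence of sets becomes a Sobolev map after a change of variable. Throughout, $2\le k\le n$.

\subsection{A single squeeze}

A \emph{$k$-join} is a function $t\colon\S^n\to[0,1]$ that is affine on the simplices of some triangulation, takes only the values $0$ and $1$ at vertices, and equals $1$ at $k$ or more vertices of each $n$-simplex. Its \emph{size} is the largest diameter of a simplex on which $t$ is not identically $1$.

Each such $n$-simplex is the join of a face $\alpha$ on which $t=0$ and a face $\beta$ on which $t=1$, and $\dim\beta\ge k-1$. Its points have the form $(1-s)a+sb$, where $a\in\alpha$, $b\in\beta$ and $s$ is the value of $t$. The volume element is comparable to
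\begin{equation}\label{eq:volume}
(1-s)^{\dim\alpha}s^{\dim\beta}\,ds\,da\,db .
\end{equation}
In particular $1/t\in L^p(\S^n)$ for $p<k$. The polyhedron $\{t=0\}$ has dimension at most $n-k$.

Let $0<\theta\le1$ and $0<\eta\le\theta/2$. Let $\mu$ be affine on $[0,\eta]$ and on $[\eta,1]$, with $\mu(0)=0$, $\mu(\eta)=\theta$ and $\mu(1)=1$. Define $\kappa\colon\S^n\to\S^n$ by
\[
\kappa\bigl((1-s)a+sb\bigr)=(1-\mu(s))a+\mu(s)b ,
\]
and let $\kappa$ be the identity on $\{t=1\}$. Write $A=\{t\ge\theta\}$.

The map $\kappa$ is Lipschitz, and it moves points by at most the size of $t$. It is a uniform limit of homeomorphisms, as one sees by making $\mu$ strictly increasing. It takes $\{t\ge\eta\}$ into $A$, and it takes $\{t<\eta\}$ onto $\S^n\setminus A$ by a locally bilipschitz homeomorphism.

\begin{lem}\label{lem:single}
The following hold, with constants independent of $\eta$.
\begin{itemize}
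\item[(i)] $|D\kappa|\le C/\max(t,\eta)$ almost everywhere.
\item[(ii)] If $\theta<1$, then $\kappa$ is a homeomorphism and $\kappa^{-1}$ is $C$-Lipschitz.
\item[(iii)] If $H\ge0$ is integrable and is bounded near $A$, then $\int_{\{t<\eta\}}H\circ\kappa\le C(H)\eta^k$.
\end{itemize}
\end{lem}

\begin{proof}
The map $\kappa$ multiplies the barycentric coordinates belonging to $\alpha$ by $(1-\mu(s))/(1-s)$ and those belonging to $\beta$ by $\mu(s)/s$. Hence
\[
|D\kappa|\le C\Bigl(\frac{\mu(s)}{s}+\frac{1-\mu(s)}{1-s}+\mu'(s)\Bigr),
\]
which gives (i). The same bound with $\mu^{-1}$ in place of $\mu$ is at most $C/(1-\theta)$, which gives (ii).

For (iii), use \eqref{eq:volume} and substitute $s'=\theta s/\eta$. The contribution of one simplex is at most
\[
C\Bigl(\frac\eta\theta\Bigr)^{\dim\beta+1}\int_0^\theta\!\int_\alpha\!\int_\beta H\bigl((1-s')a+s'b\bigr)\,(s')^{\dim\beta}\,db\,da\,ds' .
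\]
There is $s_0<\theta$ such that $H$ is bounded on $\{t\ge s_0\}$. The part $s'\le s_0$ of the last integral is bounded by a multiple of $\int H$, by \eqref{eq:volume}. So the integral is finite, and $\dim\beta+1\ge k$ completes the proof.
\end{proof}

\subsection{Iterated squeezes}

\begin{prop}\label{prop:squeeze}
Let $t_1,t_2,\dots$ be $k$-joins with summable sizes, let $\theta_j\in(0,1]$, and put $A_j=\{t_j\ge\theta_j\}$. Suppose that $t_{j+1}=1$ on $A_j$ for each $j$. Let $\Psi\colon\S^n\to X$ be a continuous map that is Lipschitz on each $A_j$.

Then there are $\eta_j\in(0,\theta_j/2]$ such that the associated maps $\Pi_j=\kappa_j\circ\cdots\circ\kappa_1$ converge uniformly to a map $\Pi$, and $\Psi\circ\Pi\in W^{1,p}(\S^n,X)$ for all $p<k$.
\end{prop}

\begin{proof}
The maps $\Pi_j$ converge uniformly for any choice of the $\eta_j$, because the sizes are summable. Write $f=\Psi\circ\Pi$, $\Pi_0=\id$, $Z_0=\S^n$, and
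\[
Z_j=\Pi_j^{-1}(\S^n\setminus A_j)=\Pi_{j-1}^{-1}\{t_j<\eta_j\}.
\]
The open sets $Z_j$ decrease. By induction, $\Pi_j\colon Z_j\to\S^n\setminus A_j$ is a locally bilipschitz homeomorphism. The compact set $\{t_j\le1/2\}$ misses $A_{j-1}$. Hence $\Pi_{j-1}$ is bilipschitz on the preimage of this set, with a constant that depends only on choices made before $\eta_j$.

The maps $\kappa_i$ with $i>j$ fix $A_j$ pointwise. Outside $Z_j$ we therefore have $\Pi=\Pi_j$, with values in $A_j$, and $f$ is Lipschitz there. By Lemma \ref{lem:single}(i), there are constants $M_j$, independent of all the $\eta_i$, such that for every $1$-Lipschitz function $u$ on $X$,
\begin{equation}\label{eq:upper}
|\nabla(u\circ f)|\le g:=\frac{M_j}{t_j\circ\Pi_{j-1}}\,|D\Pi_{j-1}|\quad\text{a.e.\ on }Z_{j-1}\setminus Z_j .
\end{equation}
On $Z_0\setminus Z_1$ the function $g$ belongs to $L^p$ for all $p<k$.

Choose exponents $1\le p_j<k$ increasing to $k$, and suppose that $\eta_1,\dots,\eta_{j-1}$ have been fixed. The function $H=(M_{j+1}/t_{j+1})^{p_j}$ is integrable and is bounded near $A_j$. Changing variables by $\Pi_{j-1}$ and using Lemma \ref{lem:single}(i) and (iii), we obtain
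\[
\int_{Z_j\setminus Z_{j+1}}g^{p_j}\le\int_{Z_j}(H\circ\Pi_j)|D\Pi_j|^{p_j}\le C\eta_j^{-p_j}\int_{\{t_j<\eta_j\}}H\circ\kappa_j\le C\eta_j^{k-p_j}.
\]
Here $C$ is independent of $\eta_j$ and of the later choices.

Moreover, $\overline{Z_j}$ is a bilipschitz image of a subset of the $C\eta_j$-neighborhood of the polyhedron $\{t_j=0\}$. It can thus be covered by $C\eta_j^{k-n}$ balls of radius $C\eta_j$. Since $k\ge2$, we may choose $\eta_j$ so small that each of the following is at most $2^{-j}$: the integral above, the volume of $Z_j$, and the sum of the $(n-1)$st powers of the radii of these balls.

With these choices $g\in L^p(\S^n)$ for every $p<k$, because $g^p\le1+g^{p_j}$ when $p\le p_j$. The compact set $Z=\bigcap_j\overline{Z_j}$ has Hausdorff $(n-1)$-measure zero, and $f$ is locally Lipschitz outside $Z$. In any chart, almost every line parallel to a coordinate axis misses $Z$. So $u\circ f$ is absolutely continuous on almost every such line, and \eqref{eq:upper} shows that $f\in W^{1,p}$.
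\end{proof}

\section{Existence of parametrizations}\label{sec:positive}

Both existence statements follow from Proposition \ref{prop:squeeze}. For almost smooth spheres we take $\Psi=\id$. For general spheres we first construct a map $\Psi$ that makes a dense sequence of graphs rectifiable.

\subsection{Almost smooth spheres}

\begin{proof}[Proof of Theorem \ref{thm:smooth}(a)]
Let $S$ be the singular set. We choose $k$-joins $t_j$ and numbers $\theta_j<1$ inductively, so that $U_j=\{t_j<\theta_j\}$ contains $S$. Put $U_0=\S^n$. Let $C_i\ge1$ be the constant in Lemma \ref{lem:single}(ii) for the pair $(t_i,\theta_i)$; it does not depend on $\eta_i$.

Take a triangulation whose $(k-1)$-skeleton misses $S$. We take its mesh to be less than $2^{-j}/(C_1\cdots C_{j-1})$, and so small that every simplex meeting $S$ lies in $U_{j-1}$. Let $t_j$ be affine on the barycentric subdivision, with value $0$ at the barycenters of the simplices that meet $S$ and value $1$ at the other barycenters.

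Each $n$-simplex of the subdivision has $k$ vertices that are barycenters of simplices of dimension at most $k-1$. So $t_j$ is a $k$-join. Moreover,
\[
S\subset\{t_j<1\}\subset U_{j-1}.
\]
By compactness we can choose $\theta_j<1$ with $S\subset\{t_j<\theta_j\}$.

The sets $A_j=\S^n\setminus U_j$ are compact and miss $S$, so the identity map $\Psi\colon\S^n\to X$ is Lipschitz on each of them. Also $t_{j+1}=1$ on $A_j$. Proposition \ref{prop:squeeze} gives a map $\Pi\colon\S^n\to X$ that belongs to $W^{1,p}$ for all $p<k$.

Each $\Pi_j$ is a homeomorphism, and $\Pi_{j-1}^{-1}$ is Lipschitz with constant $C_1\cdots C_{j-1}$. Since $\Pi_j^{-1}=\Pi_{j-1}^{-1}\circ\kappa_j^{-1}$, the maps $\Pi_j^{-1}$ and $\Pi_{j-1}^{-1}$ differ by at most $2^{-j}$. The inverses therefore converge uniformly, and their limit is the inverse of $\Pi$.
\end{proof}

\subsection{Quasiconvex spheres}

We use the following case of a theorem of Bing and Kister \cite{BKi}. \emph{Let $n\ge4$, let $\Gamma$ be a finite graph, and let $e_0,e_1\colon\Gamma\to\R^n$ be piecewise linear embeddings with $|e_0-e_1|<\varepsilon$. Then there is a compactly supported piecewise linear homeomorphism $\chi$ of $\R^n$ with $\chi\circ e_0=e_1$ and $|\chi-\id|<\varepsilon$.}

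Identify $\S^n$ radially with the boundary of an $(n+1)$-simplex. Let $K_j$ be the $j$th barycentric subdivision, and let $\Gamma_j$ be its $1$-skeleton.

\begin{lem}\label{lem:graphs}
Let $n\ge3$ and let $X=(\S^n,d)$ be quasiconvex. There is a continuous map $\Psi\colon\S^n\to X$ of degree one that is Lipschitz on every $\Gamma_j$. If $n\ge4$, it may be taken to be a uniform limit of homeomorphisms.
\end{lem}

\begin{proof}
Remove a point that lies on no $\Gamma_j$, and identify its complement piecewise linearly with $\R^n$. We write $|\cdot|$ for the Euclidean distance there. The inclusion $\R^n\to X$ is uniformly continuous.

By quasiconvexity, any path in $\R^n$ can be uniformly approximated, with fixed endpoints, by a path that is Lipschitz as a map into $X$. Indeed, subdivide it finely and join consecutive points by short paths of constant speed.

Let $n\ge4$. We construct compactly supported piecewise linear homeomorphisms $h_j$ of $\R^n$ and maps $\gamma_j\colon\Gamma_j\to\R^n$, Lipschitz as maps into $X$, such that
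\[
\gamma_j|_{\Gamma_{j-1}}=\gamma_{j-1},\qquad|\gamma_j-h_j|<2^{-j}\text{ on }\Gamma_j,\qquad|h_j-h_{j-1}|<2^{1-j}.
\]
Begin with $h_0=\id$ and an approximation $\gamma_0$ of the inclusion of $\Gamma_0$.

Given $h_{j-1}$ and $\gamma_{j-1}$, extend $\gamma_{j-1}$ continuously to $\Gamma_j$, keeping it within $2^{1-j}$ of $h_{j-1}$. Approximate the extension on each new edge by a Lipschitz path. This gives $\gamma_j$, with $|\gamma_j-h_{j-1}|<2^{1-j}$ on $\Gamma_j$. By general position there is a piecewise linear embedding $e\colon\Gamma_j\to\R^n$ with $|e-\gamma_j|<2^{-j}$ and $|e-h_{j-1}|<2^{1-j}$. The theorem of Bing and Kister gives $\chi$ with $\chi\circ h_{j-1}=e$ on $\Gamma_j$ and $|\chi-\id|<2^{1-j}$. Put $h_j=\chi\circ h_{j-1}$.

Extended by the identity at the removed point, the maps $h_j$ converge uniformly to a map $\Psi\colon\S^n\to X$, and $\Psi=\gamma_j$ on $\Gamma_j$.

For $n=3$ we argue in the same way, but let $h_j$ be any continuous extension of $\gamma_j$ that is within $2^{1-j}$ of $h_{j-1}$ and agrees with it outside a compact set. Each $h_j$ has degree one, and so does the limit.
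\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(a)]
Let $t_j$ be affine on $K_{j+1}$, with value $1$ at the barycenters of the vertices and edges of $K_j$ and value $0$ at the other barycenters. Then $t_j$ is a $2$-join, and the sizes decay geometrically. With $\theta_j=1$ we have $A_j=\Gamma_j$, and $t_{j+1}=1$ on $A_j$.

Apply Proposition \ref{prop:squeeze} to the map $\Psi$ of Lemma \ref{lem:graphs}. The map $f=\Psi\circ\Pi$ belongs to $W^{1,p}$ for all $p<2$. Since $\Pi$ is a uniform limit of orientation preserving homeomorphisms, $f$ has degree one. For $n\ge4$ the map $\Psi$ is also a uniform limit of homeomorphisms, and hence so is $f$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMW} G.~Basso, D.~Marti, and S.~Wenger, \emph{Geometric and analytic structures on metric spaces homeomorphic to a manifold}, arXiv:2303.13490.

\bibitem{Bing} R.~H.~Bing, \emph{A homeomorphism between the $3$-sphere and the sum of two solid horned spheres}, Ann. of Math. (2) 56 (1952), 354--362.

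\bibitem{BKi} R.~H.~Bing and J.~M.~Kister, \emph{Taming complexes in hyperplanes}, Duke Math. J. 31 (1964), 491--511.

\bibitem{Bla} W.~A.~Blankinship, \emph{Generalization of a construction of Antoine}, Ann. of Math. (2) 53 (1951), 276--297.

\bibitem{BK} M.~Bonk and B.~Kleiner, \emph{Quasisymmetric parametrizations of two-dimensional metric spheres}, Invent. Math. 150 (2002), 127--183.

\bibitem{DPT} G.~C.~David, P.~Pankka, and J.~T.~Tyson, \emph{The Heinonen--Semmes problems after thirty years}, arXiv:2510.19179.

\bibitem{Edw} R.~D.~Edwards, \emph{Demension theory, I}, in Geometric Topology, Lecture Notes in Math. 438, Springer, 1975, 195--211.

\bibitem{FSk} M.~H.~Freedman and R.~Skora, \emph{Strange actions of groups on spheres}, J. Differential Geom. 25 (1987), 75--98.

\bibitem{FSt} M.~Freedman and M.~Starbird, \emph{The geometry of the Bing involution}, arXiv:2209.07597.

\bibitem{Haj} P.~Haj{\l}asz, \emph{Approximation of Sobolev mappings}, Nonlinear Anal. 22 (1994), 1579--1591.

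\bibitem{HKST} J.~Heinonen, P.~Koskela, N.~Shanmugalingam, and J.~T.~Tyson, \emph{Sobolev classes of Banach space-valued functions and quasiconformal mappings}, J. Anal. Math. 85 (2001), 87--139.

\bibitem{HS} J.~Heinonen and S.~Semmes, \emph{Thirty-three yes or no questions about mappings, measures, and metrics}, Conform. Geom. Dyn. 1 (1997), 1--12.

\bibitem{HW} J.~Heinonen and J.-M.~Wu, \emph{Quasisymmetric nonparametrization and spaces associated with the Whitehead continuum}, Geom. Topol. 14 (2010), 773--798.

\bibitem{LW} A.~Lytchak and S.~Wenger, \emph{Canonical parameterizations of metric disks}, Duke Math. J. 169 (2020), 761--797.

\bibitem{MW} D.~Meier and S.~Wenger, \emph{Quasiconformal almost parametrizations of metric surfaces}, J. Eur. Math. Soc. (2025).

\bibitem{NR1} D.~Ntalampekos and M.~Romney, \emph{Polyhedral approximation of metric surfaces and applications to uniformization}, Duke Math. J. 172 (2023), 1673--1734.

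\bibitem{NR2} D.~Ntalampekos and M.~Romney, \emph{Polyhedral approximation and uniformization for non-length surfaces}, arXiv:2206.01128.

\bibitem{OP} J.~Onninen and P.~Pankka, \emph{Bing meets Sobolev}, 2019.

\bibitem{PV} P.~Pankka and V.~Vellis, \emph{Quasiconformal non-parametrizability of almost smooth spheres}, Selecta Math. (N.S.) 23 (2017); arXiv:1505.05293.

\bibitem{PW} P.~Pankka and J.-M.~Wu, \emph{Geometry and quasisymmetric parametrization of Semmes spaces}, Rev. Mat. Iberoam. 30 (2014), 893--960.

\bibitem{Res} Yu.~G.~Reshetnyak, \emph{Sobolev-type classes of functions with values in a metric space}, Siberian Math. J. 38 (1997), 567--583.

\bibitem{Sem1} S.~Semmes, \emph{Good metric spaces without good parameterizations}, Rev. Mat. Iberoamericana 12 (1996), 187--275.

\bibitem{Sem2} S.~Semmes, \emph{Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincar\'e inequalities}, Selecta Math. (N.S.) 2 (1996), 155--295.

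\bibitem{Stein} E.~M.~Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\end{thebibliography}

\end{document}
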